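\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\CP}{\mathbb CP^2}
\newcommand{\CPb}{\overline{\mathbb CP^2}}
\newcommand{\g}{\mathfrak g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\FF}{\mathbb F}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\begin{abstract}
Khodorovskiy showed that the rational homology balls $B_n$ of Fintushel and Stern embed smoothly, for all odd $n$, in a neighborhood of a $(-4)$-sphere. We prove a converse for closed definite $4$-manifolds with $H_1=0$. A positive definite one contains $B_n$ for only finitely many $n$. In a negative definite one, every embedding of $B_n$ with $n$ large is homologically of her type. The bounds depend only on $b_2$. The obstruction goes beyond Donaldson's theorem. It comes from a finite-dimensional gauge theory with structure group $PGL_2(\R)$.
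\end{abstract}

\title[Rational homology balls in definite $4$-manifolds]{Bounds on Smooth Embeddings of Rational Homology Balls in Definite $4$-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The rational blow-down of Fintushel and Stern \cite{FS2} exchanges two fillings of the lens space $L(n^2,n-1)$, $n\ge2$. One is the linear plumbing $C_n$ of spheres $S_1,\dots,S_{n-1}$ with squares $-(n+2),-2,\dots,-2$. The other is a rational homology ball $B_n$, whose fundamental group $\Z/n$ is carried by its boundary. In this paper manifolds are smooth, connected and oriented, and embeddings of $4$-manifolds are smooth and preserve orientation.

\begin{defn}
If $B_n\subset X$, put $X_0=X\setminus\operatorname{int}B_n$. The manifold $X'=X_0\cup C_n$ is the \emph{rational blow-up} of $X$ along $B_n$.
\end{defn}

Khodorovskiy \cite{Kh} asked which $4$-manifolds can be rationally blown up. Writing $V_m$ for the disk bundle over $S^2$ with Euler number $m$, she found embeddings
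\begin{equation}\label{e:kh}
B_n\subset V_{-n-1},\qquad B_n\subset V_{-4}\ \ (n\text{ odd}),\qquad B_n\subset B_2\#\CPb\ \ (n\text{ even}).
\end{equation}
So $n$ can be unbounded in a fixed manifold, in contrast with algebraic geometry. She also asked whether a bound returns once embeddings of this kind are set aside. For definite manifolds we prove the following.

\begin{thm}\label{t:pos}
For every $b$ there is an $N(b)$ with the following property. If $X$ is a closed positive definite $4$-manifold with $H_1(X;\Z)=0$ and $b_2(X)=b$, then $B_n$ does not embed in $X$ for any $n>N(b)$.
\end{thm}

\begin{thm}\label{t:neg}
Let $X$ be a closed negative definite $4$-manifold with $H_1(X;\Z)=0$ and $b_2(X)=b$, and let $B_n\subset X$ with $n>N(b)$. Then there are mutually orthogonal classes $y,e_1,\dots,e_{n-1}\in H_2(X';\Z)$, with $y^2=-4$ and $e_i^2=-1$, such that
\[
[S_1]=y+e_2+\dots+e_{n-1},\qquad [S_i]=e_{i-1}-e_i\quad(2\le i\le n-1).
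\]
\end{thm}

These are the classes that arise from the embedding $B_n\subset V_{-4}$. Two classification results follow. For $b\ge1$ and $n$ large, $B_n$ embeds in $\#^b\CPb$ exactly when $n$ is odd or $b\ge4$ (Corollary~\ref{c:sum}). The bundle $V_m$ contains infinitely many of the $B_n$ exactly when $m=-1$ or $m=-4$ (Corollary~\ref{c:V}). We assume nothing about the fundamental group or the handles of $X_0$. The proof does not give an explicit value of $N(b)$.

Both theorems are deduced from a statement about two spheres.

\begin{thm}\label{t:two}
For every $b$ there is an $N_0(b)$ with the following property. Let $Z$ be a closed $4$-manifold with $H_1(Z;\Z)=0$, and let $\Sigma_1,\Sigma_2\subset Z$ be spheres meeting transversally in one point, with $\Sigma_1^2=\ell$ and $\Sigma_2^2=-k$, where $0<k\le2\ell$. Suppose that there is an orthogonal splitting $H_2(Z;\Z)=\Lambda\oplus\langle f,\Sigma_2\rangle$, in which $\Lambda$ is the standard positive lattice $\Z^b$, and
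\[
f^2=0,\qquad f\cdot\Sigma_2=1,\qquad [\Sigma_1]=y+f\ \text{ with }y\in\Lambda .
\]
Then $k\le N_0(b)$.
\end{thm}

The proof has the shape of Fintushel and Stern's argument in \cite{FS1}: a moduli space of small energy cannot be compact, have positive dimension, and contain just one reducible. We use $PGL_2(\R)$ connections with a small holonomy around the spheres, in the spirit of Kronheimer and Mrowka \cite{KM}. The equations are modeled on a real form of the Kapustin--Witten equations \cite{KW}, and their index is the quantity in Rokhlin's genus bound for divisible classes \cite{Ro}. Solutions of such equations can escape to infinity, in ways that are hard to analyze \cite{Ta}. We avoid this analysis by working on a triangulation, where the connections form a real algebraic variety. The equations extend to a closed manifold compactifying this variety, so a family of solutions that reaches infinity continues on the other side.

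Section~\ref{s:plumb} describes the plumbings we need, and Section~\ref{s:known} compares our results with known embeddings and obstructions. Section~\ref{s:conn} describes the connections. Theorem~\ref{t:two} is proved in Section~\ref{s:two}, and Theorems~\ref{t:pos} and~\ref{t:neg} in Section~\ref{s:main}. Section~\ref{s:simple} returns to Khodorovskiy's ``simple'' embeddings.

\section{Description of the plumbings bounded by $L(n^2,n-1)$}\label{s:plumb}

Consider the linear plumbing with weights $(\ell+1,2,\dots,2)$, where there are $k-1$ twos. For $(\ell,k)=(n-1,n+1)$ its boundary is $\partial B_n$. For $(\ell,k)=(n+1,n-1)$ it is $-C_n$.

Let $B_n\subset X$, where $X$ is closed and definite, $H_1(X)=0$ and $b_2(X)=b$. If $X$ is positive definite, take $(\ell,k)=(n-1,n+1)$ and let $Y$ be the union of $X_0$ and this plumbing. If $X$ is negative definite, take $(\ell,k)=(n+1,n-1)$ and $Y=-X'$. In both cases $Y$ is positive definite. By Mayer--Vietoris, $H_1(\partial X_0)\to H_1(X_0)$ is onto, so $H_1(Y)=0$.

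\begin{lem}\label{l:lattice}
Let $n\ge6$. There is an orthogonal splitting $H_2(Y)=\langle e_1,\dots,e_k\rangle\oplus\Lambda$, with the $e_i$ orthonormal and $\Lambda\cong\Z^b$, such that the spheres of square $2$ represent $e_1-e_2,\dots,e_{k-1}-e_k$. Up to sign, the first sphere represents one of the following, where $y\in\Lambda$:
\begin{enumerate}[\rm(I)]
\item $y+e_1$, with $y^2=\ell$;
\item $y-e_2-\dots-e_k$, with $y^2=4$.
\end{enumerate}
Case {\rm(II)} occurs only if $X$ is negative definite. In case {\rm(I)} there is a triple $(Z,\Sigma_1,\Sigma_2)$ as in Theorem~\ref{t:two}, with these values of $b$, $\ell$ and $k$.
\end{lem}

\begin{proof}
By Donaldson's theorem \cite{Do}, $H_2(Y)$ is the standard lattice of rank $k+b$. A chain of at least four vectors of square $2$ has the stated form in a suitable basis. The first sphere is then, up to sign, $y+e_1+\kappa(e_1+\dots+e_k)$, where
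\[
y^2+(1+\kappa)^2+(k-1)\kappa^2=\ell+1 .
\]
The solutions with $y\ne0$ are (I) and, when $\ell=k+2$, (II). If $y=0$, then $\Lambda$ is orthogonal to the plumbing, so it comes from $H_2(X_0)$. As $\Lambda$ is unimodular of rank $b$, the map $H_2(X_0)\to H_2(X)$ is then onto. Mayer--Vietoris gives $\Z/n^2\cong H_1(X_0)\oplus\Z/n$, which is impossible.

In case (I), blow up a point of the last sphere, so that its square becomes $1$, and let $e_0$ be the exceptional class. Now blow down $(+1)$-spheres along the chain, $k-1$ times. This leaves a manifold $Z$ with $H_1(Z)=0$ containing a chain $(\ell,-k)$. The classes blown down are $e_i-e_k+e_0$ for $1\le i<k$. Hence $\Lambda$ survives, and $[\Sigma_1]=y+f$ with $f=e_k-e_0$.
\end{proof}

\section{Embeddings of $B_n$ obtained from spheres, and known obstructions}\label{s:known}

In a negative definite manifold, the embeddings \eqref{e:kh} obtained from a $(-n-1)$-sphere and from a $(-4)$-sphere are of types (I) and (II) respectively. They were extended to the more general balls $B_{p,q}$ by H.~Park, J.~Park and Shin \cite{PPS}. Owens \cite{Ow}, Lisca and Parma \cite{LP}, and Golla and Owens \cite{GO} found infinite families of the $B_{p,q}$ in $\CP$ and in $\CPb$. In the symplectic category there are strong restrictions, due to Evans and Smith \cite{ES1,ES2}. For example, $B_n$ embeds symplectically in $\CP$ only for $n=2,5$.

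The smooth obstructions in \cite{AP,Ca,Ow} come from lattice embeddings, together with a spin condition when $n$ is even \cite{Ca}. They do not bound $n$. Indeed, the lattice in case (I) exists for $\CP$ whenever $n-1$ is a square, and it exists for every $n$ when $b\ge4$. Ballinger \cite{Ba} points out the same gap for spheres of large square in $\#^b\CP$. Our task is to exclude case (I) for large $n$.

\section{Description of the connections}\label{s:conn}

Let $Z$ and $\Sigma=\Sigma_1\cup\Sigma_2$ be as in Theorem~\ref{t:two}. The word ``bounded'' and the notation $O(\cdot)$ refer to absolute constants, independent of $Z$ and of the small parameters chosen below. A constant that may depend on all these choices is written $C_Z$.

\subsection{The triangulation}
A complex has \emph{bounded degree} if each vertex lies in a bounded number of cells.

A neighborhood $V$ of $\Sigma$ is glued along solid tori from the following blocks: a neighborhood of the double point, two caps $D^2\times D^2$, and $\ell+k$ disk bundles over an annulus, of relative Euler number $\pm1$. Triangulate each type of block once and for all, compatibly on the solid tori, so that $\Sigma_1$, $\Sigma_2$ and $\Sigma$ are full subcomplexes. Then $\Sigma_2$ consists of two disks and a row of $k$ annuli, each with a bounded number of triangles.

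\begin{lem}\label{l:tri}
This triangulation of $V$ extends to a smooth triangulation $T$ of $Z$ of bounded degree.
\end{lem}

\begin{proof}
We follow the usual construction \cite[\S\S9--10]{Mu}, using three operations that keep the degree bounded. The first is to intersect the cells of two linear complexes of bounded degree. The second is to triangulate a convex cell by coning, when its boundary has a bounded number of cells. The third is \emph{grading}: given a simplexwise linear function and levels $r_1<\dots<r_j$, use the $2^i$-fold edgewise subdivision between the levels $r_i$ and $r_{i+1}$. Grading changes nothing below $r_1$ and is as fine as we like above $r_j$.

Add a collar to $V$. Cover the rest of $Z$ by five families of charts that miss $V$, with the charts in each family disjoint. To add a chart $\R^4$ to the complex $A$ built so far, choose large concentric simplices $\Delta\subset\Delta'\subset\R^4$. Subdivide $A$ finely, grading in the collar so that $V$ is unchanged, and make it linear near $\Delta'$ by a secant approximation. Give $\Delta'$ a graded triangulation that does not subdivide $\partial\Delta'$. Take it so fine near $\Delta$ that each of its simplices meeting $\Delta$ meets only boundedly many simplices of $A$. Intersect $A$ with this triangulation. Then add the simplices meeting $\Delta$, cutting each along the face hyperplanes of those simplices of $A$ that it meets, and cone. The charts of one family are added simultaneously, so after five rounds the degree is still bounded.
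\end{proof}

For a set $A$ of vertices of $T$, let $\lambda(A)\colon Z\to[0,1]$ be the sum of their barycentric coordinates. Cut every simplex of $T$ along all the hyperplanes $\lambda(A)=\frac12$. This gives a complex $P$ of convex cells, whose $4$-cells we call \emph{chambers}. Let $K$ be the barycentric subdivision of $P$. It has bounded degree. The \emph{first vertex} of a simplex of $K$ is the barycenter of its smallest cell. It lies on $\Sigma$ if the simplex meets $\Sigma$. We write $W$ for the Whitney map from cochains to forms.

Let $\nu\Sigma$ be the union of the simplices of $K$ meeting $\Sigma$. Sending each cell of $P$ to its intersection with $\Sigma$ defines a simplicial retraction $\pi\colon\nu\Sigma\to\Sigma$. Choose Thom forms for $\Sigma_1$ and $\Sigma_2$ with small support, block by block, and integrate them over triangles. We obtain real cocycles $\delta_1,\delta_2$ on $K$ with bounded values. The cocycle $\delta_i$ is dual to $\Sigma_i$ and vanishes on triangles disjoint from $\Sigma_i$.

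\subsection{Connections and norms}
Let $G=PGL_2(\R)$ act on $\g=\mathfrak{sl}_2(\R)$, with the form $\langle\xi,\xi'\rangle=-2\operatorname{tr}(\xi\xi')$ of signature $(1,2)$. Fix $\sigma_0$ with $\langle\sigma_0,\sigma_0\rangle=1$. Its stabilizer is $SO(2)$. The positive lines in $\g$ form the hyperbolic plane $\HH$, and each $h\in\HH$ defines a Euclidean norm
\[
|\xi|_h^2=2\langle\xi,h\rangle^2/\langle h,h\rangle-\langle\xi,\xi\rangle .
\]
Along a geodesic with parameter $r$, these norms have a common orthogonal basis, whose vectors have lengths $e^r,1,e^{-r}$.

Fix a maximal tree in $K$. A \emph{configuration} consists of:
\begin{itemize}
\item transports $U_{vw}=U_{wv}^{-1}\in G$ from $w$ to $v$ on the edges of $K$, equal to $1$ on the tree;
\item vectors $\sigma_v\in\g$ with $\langle\sigma_v,\sigma_v\rangle=1$ at the vertices of $\Sigma$, equal to $\sigma_0$ at the double point.
\end{itemize}
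As $G$ is not compact, we need norms in order to say that a holonomy is small. We construct them as rational functions of the configuration.

For $h_1,h_2,h_3\in\HH$ put
\[
m=\langle h_2,h_3\rangle h_1+\langle h_1,h_3\rangle h_2+\langle h_1,h_2\rangle h_3\in\HH .
\]
Computing $\langle m,m\rangle$ and $\langle m,h_1\rangle$ shows that $\dist(m,h_1)$ is the Gromov product $(h_2|h_3)_{h_1}$ up to $O(1)$, and similarly for $h_2,h_3$. So $m$ is a coarse center of the triangle.

Let $Q$ be a chamber in a $4$-simplex of $T$. Call a set $A$ of vertices of this simplex a \emph{majority} for $Q$ if $\lambda(A)\ge\frac12$ on $Q$. This defines a monotone self-dual Boolean function. Every such function is a composite of three-variable majority functions \cite{Po}. Fix one expression for each function, and replace each three-variable majority by $m$. We obtain an equivariant polynomial map $\med_Q\colon(\HH)^5\to\HH$.

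In a tree, the same expression gives the unique point none of whose branches contains a majority. A bounded number of points of $\HH$ can be approximated by points of a tree with additive error $O(1)$ \cite[Ch.~2]{GH}. Hence, for every $o\in\HH$,
\begin{equation}\label{e:med}
\dist\bigl(o,\med_Q(h_u)\bigr)=\max_{A\text{ majority}}\ \min_{u,u'\in A}(h_u|h_{u'})_o+O(1).
\end{equation}

Let $u$ be a vertex of $T$, and $v\neq u$ a vertex of $K$ in its closed star. We define an edge path from $v$ to $u$. The straight segment from $v$ to $u$ first runs through the interior of some cell of $P$. Go to the barycenter of this cell, then to the barycenter of the open face at which the segment exits or ends, and repeat. Each step either reaches $u$ or lowers the number of hyperplanes strictly separating us from $u$, so the process stops.

Put $h_u=\sigma_u$ if $u\in\Sigma$, and $h_u=\sigma_0$ otherwise. Let $h_{u,v}$ be the transport of $h_u$ to $v$ along this path. For $v\in Q$ put
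\[
h_{Q,v}=\med_Q(h_{u,v}),
\]
where $u$ runs over the vertices of the $4$-simplex containing $Q$.

\begin{defn}
A configuration is \emph{$(R,\eta)$-admissible} if:
\begin{enumerate}[(a)]
\item $\dist(h_{Q,v},U_{vw}h_{Q,w})<R$ for every edge $vw$ in every chamber $Q$;
\item for every triangle in every chamber $Q$, the holonomy at its first vertex $v$ is at distance less than $\eta$ from $1$, in the Hilbert--Schmidt norm of $h_{Q,v}$;
\item $|\langle\sigma_v,U_{vw}\sigma_w\rangle-1|<\eta^2$ for every edge of $\Sigma$.
\end{enumerate}
\end{defn}

The norms of adjacent chambers may be arbitrarily far apart. On the other hand, condition (a) improves itself.

\begin{lem}\label{l:improve}
There is an absolute constant $R_0$ such that, for any $R$ and all small enough $\eta$, an $(R,\eta)$-admissible configuration satisfies {\rm(a)} with $R_0$ in place of $R$. Moreover $\dist(h_{Q,v},\sigma_v)=O(1)$ for $v\in Q\cap\Sigma$.
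\end{lem}

\begin{proof}
Let $\rho_o$ be the Euclidean distance in the Poincar\'e disk centered at $o$. In this disk $e^{-(h|h')_o}$ is comparable to $|1-\bar hh'|$. This has two consequences. First, by \eqref{e:med}, if $o=\med_Q(h_u)$ and each $\rho_o(h_u,h_u')$ is below an absolute constant, then $\dist(o,\med_Q(h'_u))=O(1)$. Second, if $o'$ is at bounded distance from the segment $[o,h]$, then in the disk centered at $o'$ we find
\begin{equation}\label{e:behind}
\rho_o(h,h')=\frac{|h-h'|(1-|o|^2)}{|1-\bar oh|\,|1-\bar oh'|}\le\frac{2|h-h'|}{|1-\bar oh|}=O(\rho_{o'}(h,h')).
\end{equation}

Call two points, given at vertices of $Q$, \emph{$Q$-close} if, after transport to a common vertex $v$ along paths of bounded length in $Q$, their distance in $\rho_{h_{Q,v}}$ is at most $C(R)\eta$. Since $Q$ is simply connected, (a) and (b) show that the choices only affect the constant $C(R)$. By the first consequence above, it suffices to show that the points $h_{u,v}$, $v\in Q$, are $Q$-close for each fixed $u$.

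We use induction on the number of hyperplanes separating $Q$ from $u$. If there are none, the paths to $u$ stay in $Q$, and the claim is clear. Otherwise, each path stays in $Q$ until it reaches a facet whose hyperplane separates $Q$ from $u$. These are the facets visible from $u$, so their union is connected. It is therefore enough to compare two vertices $v,w$ of one such facet.

Let $Q'$ be the chamber on the other side of this facet. By induction $h_{u,v}$ and $h_{u,w}$ are $Q'$-close. The majorities for $Q$ and $Q'$ differ on a single partition of the vertices, and $Q'$ chooses the part containing $u$. In a tree, $\med_{Q'}$ therefore lies between $\med_Q$ and the point labeled $u$. So $h_{Q',v}$ is at bounded distance from $[h_{Q,v},h_{u,v}]$, and \eqref{e:behind} completes the induction.

Finally, let $v\in\Sigma$. The vertices $u$ of the smallest simplex of $T$ containing $v$ form a majority for every $Q\ni v$. Their paths to $v$ stay in $\Sigma$, so the points $h_{u,v}$ are near $\sigma_v$ by (c). This gives the last assertion.
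\end{proof}

From now on $R=R_0+1$, the constant $\eta$ is small, and we just say \emph{admissible}.

\subsection{The signature operators}
Fix an admissible configuration. For a simplex $\tau$ of $K$ with first vertex $v$, let $\g_\tau$ be $\g$ with the norm
\[
|\xi|_\tau^2=\sum_{Q\supset\tau}|\xi|^2_{h_{Q,v}} .
\]
For $\tau\subset\tau'$ the transport $\g_\tau\to\g_{\tau'}$ is bounded, and these maps are compatible with composition up to $O(\eta)$. So the cochain space $\cC=\bigoplus\g_\tau$ has a bounded twisted coboundary $d$ with $d^2=O(\eta)$. Define a bounded self-adjoint operator $\star$ by
\[
(\star c,c')=\epsilon_j\int_Z\langle Wc\wedge Wc'\rangle\qquad(c\in\cC^j),
\]
where $(\epsilon_0,\dots,\epsilon_4)=(-1,-1,1,1,-1)$. On each $4$-simplex the values are first transported to its first vertex. Put $\cD=d+d^*+\star$. This is the usual signature operator of a Poincar\'e complex \cite{HR}. For unitary almost flat bundles, compare \cite{HS}.

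On $\Sigma$ we use the planes $\sigma_v^\perp$, with metric $-\langle\,,\rangle$, complex structure $\operatorname{ad}\sigma_v$ and area form $\omega$. The transport is $U_{vw}$ followed by orthogonal projection. Let $\cC_1$ be the cochains of $\Sigma_1$ with these coefficients. Define $\cD_1$ in the same way, using $\int_{\Sigma_1}\omega(Wc\wedge Wc')$ and the signs $(1,1,-1)$.

\begin{prop}\label{p:inv}
For $\eta$ below an absolute constant, $\cD$ and $\cD_1$ have bounded inverses.
\end{prop}

\begin{proof}
If not, take a sequence of counterexamples with $\eta\to0$ and with an eigenvalue tending to $0$, and pass to the ultraproduct of the Hilbert spaces. Identities valid up to $O(\eta)$ become exact. Thus $d^2=0$, and $\star d=-d^*\star$ by Stokes' theorem. It suffices to show that $\star$ induces an isomorphism on homology. For then its mapping cone is an exact complex of Hilbert spaces, so the matrix with diagonal entries $d+d^*$ and off-diagonal entries $\star$ is invertible. Hence $d+d^*\pm\star$ are invertible, a contradiction.

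We check duality locally, as in \cite{Ra}. Regard $\star$ as a map to the dual complex $\cC^\vee=\bigoplus\g_\tau^\vee$. Let $\cK$ be the total complex of
\[
\bigoplus_{\tau'}C^*(\tau';\g_{\tau'}^\vee)=\bigoplus_{\tau\subset\tau'}\g_{\tau'}^\vee .
\]
One differential is the coboundary of the closed simplex $\tau'$, and the other is signed restriction to its facets. With the usual signs, there are three bounded chain maps:
\begin{itemize}
\item $i\colon\cC\to\cK$ restricts a cochain to each $4$-simplex, using $\langle\,,\rangle$;
\item $j\colon\cC^\vee\to\cK$ includes the constant $0$-cochains;
\item $p\colon\cK\to\cC^\vee$ sends $(c_{\tau'})$ to $c'\mapsto\sum\pm\int_{\tau'}Wc_{\tau'}\wedge Wc'$.
\end{itemize}
Up to signs, $pj=1$ and $pi=\star$. Filtering by $\dim\tau'$ shows that $j$ is a quasi-isomorphism, so it remains to treat $i$. Filter its cone by $\dim\tau$. The graded pieces are sums of the augmented local chain complexes
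\begin{equation}\label{e:local}
0\to\g_\tau\to\bigoplus_{\tau'\supset\tau,\ \dim\tau'=4}\g_{\tau'}^\vee\to\bigoplus_{\tau'\supset\tau,\ \dim\tau'=3}\g_{\tau'}^\vee\to\dots\to\g_\tau^\vee\to0 .
\end{equation}
Transport everything to a vertex $v$ of $\tau$. Up to $O(\eta)$, the complex \eqref{e:local} then has constant coefficients $\g$. We must show that it has a bounded contraction.

Approximate the points $h_{u,v}$ by a tree, and give $h_{u,v}$ the weight $\lambda(\{u\})(v)$. Let $I$ be the set of points of the tree with no branch of weight greater than $\frac12$. Each edge of $I$ divides the weight in half, so $I$ contains no tripod. Thus $I$ is a segment $[0,L]$, possibly with $L=0$. It contains the median $r_Q$ of every chamber $Q\ni v$. Let $r_u\in[0,L]$ be the projection of $h_{u,v}$, and put $A_r=\{u:r_u\le r\}$. Then
\[
r_Q\le r\quad\Longleftrightarrow\quad\lambda(A_r)\ge\tfrac12\text{ on }Q .
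\]
For $0\le r<L$ we have $\lambda(A_r)(v)=\frac12$. So $\lambda(A_r)$ is nonconstant on the open simplex of $T$ containing $v$. Consequently, for every $r$, the union of the chambers with $r_Q\le r$ is, near $v$, empty, everything, or a topological half-space. The same is true of the chambers with $r_Q\ge r$.

The points $h_{Q,v}$ are at bounded distance from the points with parameters $r_Q$ on one geodesic. Up to bounded changes of norm, \eqref{e:local} therefore splits into three complexes with coefficients $\R$. In them the chamber $Q$ has weight $e^{r_Q}$, $1$ or $e^{-r_Q}$ respectively. The generator for $\tau'$ has as its norm the least weight of a chamber containing $\tau'$. The generator of the first term has as its norm the greatest weight of a chamber containing $\tau$.

The generators of norm at most a given number span a subcomplex. If this is the whole complex, it is exact because $Z$ is a manifold. Otherwise it is zero, or it computes the local homology of a half-space at a boundary point, so it is again exact. Hence there is a contraction that preserves this filtration. There are only finitely many combinatorial types of such filtered complexes, so the contraction is bounded.

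For $\cD_1$ all the norms are comparable, and the last step reduces to the local homology of a surface.
\end{proof}

\begin{prop}\label{p:sign}
Suppose that all $U_{vw}$ lie in $SO(2)$, that all $\sigma_v=\sigma_0$, and that the plane bundle $\sigma_0^\perp$ over $Z$ has Euler class $x$. Then $\cD$ has signature $\sign Z$ on the cochains with values in $\R\sigma_0$, and signature $-2(\sign Z+2x^2)$ on those with values in $\sigma_0^\perp$. The operator $\cD_1$ has signature $4\,x\cdot\Sigma_1$.
\end{prop}

\begin{proof}
Let $L$ be a Hermitian line bundle with a lattice connection of curvature $O(\eta)$. We show that the complex signature of $d+d^*+\star$ is the index of the signature operator twisted by $L$. This index is $\sign Z+2c_1(L)^2$ on $Z$. On $\Sigma_1$, where the $(1,0)$-forms are positive, it is $2\deg L$. The proposition follows, since $\langle\,,\rangle$ is negative on $\sigma_0^\perp$.

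The proof of Proposition~\ref{p:inv} applies to such connections on any triangulation of bounded degree. So the signature is unchanged by bounded rescalings of the norms, and by linear interpolation between connections on $L$ of curvature $O(\eta)$. The signature equals the spectral flow of $d+d^*+r\star$ for $-1\le r\le1$, because the parity operator conjugates $d+d^*+\star$ to $-(d+d^*-\star)$.

We use a rotation argument, as in \cite{HR}. Let $j\colon\cC'\to\cC''$ be a chain equivalence of Poincar\'e complexes with $j^*\star''j=\star'$. Then
\[
\star_\theta=\begin{pmatrix}\cos\theta\ \star'&\sin\theta\ j^*\star''\\ \sin\theta\ \star''j&-\cos\theta\ \star''\end{pmatrix}
\]
is a duality on $\cC'\oplus\cC''$, so $d+d^*\pm\star_\theta$ are invertible for all $\theta$. At $\theta=\pi/2$ the spectral flow vanishes, since $\operatorname{diag}(1,-1)$ reverses the path. At $\theta=0$ it is the difference of the spectral flows of $\cC'$ and $\cC''$. So these two agree.

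Let $K_i$ be the $2^i$-fold edgewise subdivision of $K$, or of $\Sigma_1$. These complexes have bounded degree. Give them the connections induced by Whitney interpolation. The Whitney forms of $K_i$ are Whitney forms of $K_{i+1}$, and this inclusion satisfies the hypotheses on $j$ up to $O(\eta)$. By the ultraproduct argument above, $d+d^*\pm\star_\theta$ are still invertible when $\eta$ is below an absolute constant. Thus the signature does not depend on $i$.

Now fix a smooth metric and rescale lengths by $2^i$. The disjoint union over $i$ is a triangulated manifold of bounded geometry. On such a manifold the untwisted Whitney map induces an isomorphism from $\ell^2$-cohomology to $L^2$-de Rham cohomology \cite{GKS}. Taking it as $j$, we see that the operators $d+d^*\pm\star_\theta$ are invertible uniformly in $i$ and $\theta$. Write $L$ as the image of a smooth family of Hermitian projection matrices, acting on cochains through its values at first vertices. Its commutators with these operators tend to $0$ as $i\to\infty$. So for large $i$ the operators compressed to $L$ are invertible, and the two twisted spectral flows agree. On forms, $\star$ is an involution anticommuting with $d_L+d_L^*$. There the spectral flow is the signature of $\star$ on the kernel, which is the index.
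\end{proof}

\section{Proof of Theorem~\ref{t:two}}\label{s:two}

We assume that $k$ is large in terms of $b$, and derive a contradiction.

\subsection{A class of small energy}

\begin{lem}\label{l:dio}
Given $b$ and $0<\varepsilon<\frac12$, there is a $t_0>0$ such that for every $y\in\Z^b$ there are $x\in\Z^b$ and $t\in[t_0,\varepsilon]$ with $|x-ty|^2\le\varepsilon t$.
\end{lem}

\begin{proof}
Otherwise, for each large $j$ some $y_j$ has no solution with $t\in[1/j,\varepsilon]$. A subsequence of the subgroups $\{(t,ty_j)\}\subset\R^{1+b}/\Z^{1+b}$ converges, in the Hausdorff metric, to a closed subgroup that surjects onto the first circle. Its Lie algebra contains a vector $(1,w)$. Fix $0<t<\varepsilon$ with $t|w|^2<\varepsilon$. The point $(t,tw)$ is a limit of points $(t_j,t_jy_j)$, and these give solutions for large $j$.
\end{proof}

We fix $\eta$ small, then $\varepsilon$ small compared with $\eta^2$, and take $x\in\Lambda$ and $t$ from Lemma~\ref{l:dio}. Put $M=\lceil8/t\rceil$. We add to the configuration a real variable $s$ with $|s|<1/(2\sqrt k)$. Since $t\ge t_0$ and $k$ is large, $|s|M^2\le\eta^2$. Put
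\begin{equation}\label{e:E}
E(s)=(x-t\Sigma_1-s\Sigma_2)^2=|x-ty|^2+2ts-ks^2\le2\varepsilon t .
\end{equation}
The numbers $t$ and $s$ are the holonomy parameters around the two spheres. Allowing $s$ to vary compensates for $b^-(Z)=1$.

Take every $M$th circle in the row of annuli of $\Sigma_2$, together with the last one and an arc joining them in order. Add trees to obtain a connected graph $\Gamma\subset K$ containing all vertices of $\Sigma_2$. Then
\[
b_1(\Gamma)\le k/M+2\le t\ell/4+2,
\]
and each component of $\Sigma_2\setminus\Gamma$ is a disk with $O(M)$ triangles. As $|x-ty|\le1$, we also have $x\cdot y-x^2\ge t\ell/2-\sqrt\ell-1$. Since $\ell\ge k/2$ is large,
\begin{equation}\label{e:index}
\mu:=x\cdot y-x^2-(b+1)-b_1(\Gamma)>0 .
\end{equation}

\subsection{The equations}
For an admissible configuration, let $F\in\cC^2$ be the logarithm of the holonomy divided by $2\pi$. We choose the sign so that, for an $SO(2)$ connection, $\langle F,\sigma_0\rangle$ represents the Euler class of $\sigma_0^\perp$. For an edge $vw$ of $\Sigma$ with first vertex $v$, let $a_{vw}$ be the projection of $U_{vw}\sigma_w$ to $\sigma_v^\perp$. Put
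\[
\delta=t\delta_1+s\delta_2,\qquad F'=F-\sigma\delta,\qquad
z=\Bigl(F',\ \sqrt{t/2\pi}\;a|_{\Sigma_1}\Bigr)\in\cC^2\oplus\cC_1^1 .
\]
Here $\sigma$ is evaluated at first vertices. Let $\Pi_-$ be the negative spectral projection of $\cD\oplus\cD_1$, and $q$ the quadratic form of this operator. With an auxiliary variable $\psi\in\cC^0\oplus\cC^3\oplus\cC_1^2$, our equations are
\begin{equation}\label{e:eq}
\Phi:=\bigl(\Pi_-(z+\psi),\ a|_\Gamma\bigr)=0 .
\end{equation}

To define characteristic numbers, we interpolate the connection (compare \cite{PS}). On a simplex with vertices $0,1,\dots$ and barycentric coordinates $\lambda_i$, pass to the gauge $U_{0j}=1$. Consider the solutions $(g_i)$ near $1$ of
\[
\sum_j\lambda_j\log(g_i^{-1}U_{ij}g_j)=0\quad\text{for all }i .
\]
They exist and are unique up to a common right factor. To see this, replace the right side by an unknown $\zeta\in\g$, impose $\sum\lambda_j\log g_j=0$, and apply the implicit function theorem. Then $\zeta=0$ by antisymmetry. This branch is obtained by continuation along $\exp(r\log U_{ij})$, $0\le r\le1$. So it does not depend on a choice of norm, and it is compatible with faces.

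The right orbits of these solutions form a principal $G$-bundle over $Z$, with the piecewise smooth connection $\nabla$ given by $\sum\lambda_ig_i^{-1}dg_i$. Let $\FF$ be its curvature, normalized like $F$. If the $\log U_{ij}$ on a simplex lie in one line, the connection form is their Whitney form, and $\FF=WF$ there.

Extend $\sigma$ to the vertices of $\nu\Sigma$ by $\sigma_v=U_{v,\pi(v)}\sigma_{\pi(v)}$, and over simplices by normalizing $\sum\lambda_ig_i^{-1}\sigma_i$. By the Gauss equation, $\sigma^\perp$ has Euler form
\begin{equation}\label{e:gauss}
\langle\FF,\sigma\rangle-\frac1{4\pi}\,\omega(\nabla\sigma\wedge\nabla\sigma).
\end{equation}
The minus sign is the curvature of $\HH$. Let $m_i$ be the Euler number of $\sigma^\perp$ on $\Sigma_i$, and let $p=\int_Z\langle\FF\wedge\FF\rangle$ be the Pontryagin number. Let $\Omega$ be the set of admissible $(U,\sigma,s)$ with
\[
p=x^2,\qquad m_1=x\cdot\Sigma_1=x\cdot y,\qquad m_2=x\cdot\Sigma_2=0 .
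\]

\subsection{The energy estimate}
First we control $a$ on $\Sigma_2$. The holonomy of a triangle $\tau$ meeting $\Sigma$ moves $\sigma$, at its first vertex, by $O(|F'_\tau|)$. This is because $F_\tau-F'_\tau$ is a multiple of $\sigma$. In a component $D$ of $\Sigma_2\setminus\Gamma$, the triangles and the edges between them form a tree. Apply the triangle inequality in $\HH$ along this tree, and then Cauchy--Schwarz. For every edge $e$ of $D$ this gives
\begin{equation}\label{e:S2}
|a_e|\le O\bigl(\sqrt M\,\|F'|_D\|\bigr)+C_Z\|a|_\Gamma\| .
\end{equation}

\begin{lem}\label{l:energy}
There is an absolute constant $c>0$ such that, on $\Omega$ and for all $\psi$,
\[
c\,(\|z\|^2+\|\psi\|^2)\le E(s)+C_Z\|\Phi\|^2 .
\]
\end{lem}

\begin{proof}
Put $\FF'=\FF-\sigma W\delta$. Expanding the square and using \eqref{e:gauss} gives the exact identity
\begin{equation}\label{e:CW}
\int_Z\langle\FF'\wedge\FF'\rangle+\frac1{2\pi}\int_Z\omega(\nabla\sigma\wedge\nabla\sigma)\wedge W\delta=E(s).
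\end{equation}
We compare the left side with $q(z)$. For a $4$-simplex $\Delta$, define three numbers:
\begin{itemize}
\item $\varphi$ is the largest $|F'_\tau|_\tau$ over the triangles $\tau$ meeting $\Delta$;
\item $\alpha$ is the largest $|a_e|$ over the edges of $\pi(\Delta)$, or $0$ if $\Delta$ misses $\Sigma$;
\item $\beta$ is the sum of $t$, if $\Delta$ meets $\Sigma_1$, and $|s|$, if $\Delta$ meets $\Sigma_2$.
\end{itemize}
Then $\beta\le\eta^2$. Put $\mathcal E=\|z\|^2+C_Z\|a|_\Gamma\|^2$. By \eqref{e:S2},
\begin{equation}\label{e:sums}
\sum_\Delta(\varphi^2+\beta\alpha^2)=O(\mathcal E),\qquad
|s|\sum_{\Delta\cap\Sigma_2\ne\emptyset}(\varphi^2+\alpha^2)=O(\eta\,\mathcal E).
\end{equation}
Here we used $|s|M^2\le\eta^2$ along $\Sigma_2$, and $tM=O(1)$ on the boundedly many simplices near the double point.

We work on $\Delta$ in the gauge $U_{0j}=1$ and in the norm of its chamber. The quantities $\FF-WF$ and $dF$ are smooth functions of the $\log U_{ij}$. They vanish to second order at $0$, and they vanish when the $\log U_{ij}$ lie in one line. So, for any line, they are $O(\eta)$ times the largest distance from a value of $F$ to that line. If $\Delta$ misses $\Sigma$, they are $O(\eta\varphi)$.

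Suppose that $\Delta$ meets $\Sigma$. By Lemma~\ref{l:improve}, its norm is comparable to that of $\sigma$. Each edge $vw$ of $\Delta$ is joined to its image under $\pi$ by at most two triangles meeting $\Sigma$. So
\[
U_{vw}\sigma_w-\sigma_v=(\pi^*a)_{vw}+O(\varphi+\eta\alpha),
\]
and the values of $F$ are within $O(\varphi+\beta\alpha)$ of the line of $\sigma$ at the first vertex. The form $\nabla\sigma$ depends smoothly on the data and vanishes when $\sigma$ is parallel along all edges. We obtain
\begin{equation}\label{e:errors}
|\FF'-WF'|+|dF'|=O(\eta\varphi+\beta\alpha),\qquad |\nabla\sigma-\pi^*Wa|=O(\varphi+\eta\alpha).
\end{equation}
The first of these estimates holds on every $\Delta$. On the triangles of $\Sigma_1$ we likewise have $da=O(\varphi+\eta\alpha)$.

By \eqref{e:sums} and \eqref{e:errors}, the first term of \eqref{e:CW} is $\int\langle WF'\wedge WF'\rangle+O(\eta\mathcal E)$. In the second term, the part containing $s\delta_2$ is $O(\eta\mathcal E)$. In the part containing $t\delta_1$, we may replace $\nabla\sigma$ by $\pi^*Wa$ with error $O(\eta\mathcal E)$. The form $\pi^*\omega(Wa\wedge Wa)$ is closed, so its integral against $W\delta_1$ is its integral over $\Sigma_1$. Thus
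\[
q(z)=E(s)+O(\eta\mathcal E),\qquad \|dz\|^2=O(\eta^2\mathcal E).
\]
For reasons of degree, $z\perp\psi$ and $q(z+\psi)=q(z)+2(dz,\psi)$. By Proposition~\ref{p:inv}, there is an absolute $c>0$ with $q(z+\psi)\ge2c\|z+\psi\|^2-O(\|\Pi_-(z+\psi)\|^2)$. The lemma follows when $\eta$ is small.
\end{proof}

\subsection{Compactification}
The triples $(U,\sigma,s)$, admissible or not, are the real points $\cA$ of a smooth irreducible affine variety. It is a product of copies of $PGL_2$, of quadrics $\langle\sigma,\sigma\rangle=1$, and of a line. It is important that we keep both components of $G$ and both sheets of each quadric. The rotation by $\pi$ in $SO(2)$ acts on $\cA$ as an involution $\iota$, and all our constructions are equivariant.

The norms $|\cdot|_{h_{Q,v}}$, $|\cdot|_\tau$ and $|\cdot|_{\sigma_v}$ are given by positive definite quadratic forms whose coefficients are \emph{regular}, that is, rational with no poles on $\cA$. A strictly positive regular function is a sum of squares of regular functions, by the Positivstellensatz \cite[\S4.4]{BCR}. So after Gram--Schmidt, each of these families of normed spaces embeds regularly and isometrically in a fixed Euclidean space. In these embeddings, the following have regular entries:
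\begin{itemize}
\item the projections onto these spaces and onto the planes $\sigma_v^\perp$, and the action of $\iota$;
\item the operators $\cD,\cD_1$, and the cochains $a$ and $\sigma\delta$;
\item for each holonomy $H_\tau$, its trace and $H_\tau-H_\tau^{-1}\in\operatorname{ad}\g\cong\g_\tau$;
\item in each chamber, the Lie brackets, the transports and the vectors $\sigma_v$.
\end{itemize}
All these entries are bounded on the admissible set. Admissibility itself is defined by finitely many strict upper bounds on absolute values of regular functions. Let $f_1,\dots,f_r$ be all these entries and functions, together with $s$ and their images under $\iota$.

Compactify each $PGL_2$ as the projective space of $2\times2$ matrices, each quadric by its projective closure, and the line by $\mathbb P^1$. Take the Zariski closure of the graph of $(f_1,\dots,f_r)$ in the product of this variety with $(\mathbb P^1)^r$. Resolve its singularities equivariantly, without changing the smooth locus \cite[Ch.~3]{Ko}. The real points of the result form a closed smooth manifold $\widehat\cA$, not necessarily orientable or connected. It contains $\cA$ as a dense open set, and each $f_i$ extends to a map $\widehat\cA\to\R P^1$.

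Consider the open subset of $\widehat\cA$ on which the extended admissibility inequalities hold and $|s|<1/(2\sqrt k)$. All the objects listed above extend continuously to it. So does $F$, because $F_\tau$ is $H_\tau-H_\tau^{-1}$ times a continuous function of the trace. So does $\Pi_-$, by the uniform gap in Proposition~\ref{p:inv}. In each chamber the limiting normed Lie algebras are isomorphic to $(\g,|\cdot|_{\sigma_0})$. Hence there are local frames in which the transports and $\sigma$ are continuous. The integers $p,m_1,m_2$ are sums of continuous functions of these data, so they extend as locally constant functions. Let $\widehat\Omega$ be the open set on which they take the prescribed values.

Thus $\Omega$ is dense in $\widehat\Omega$. The variable $\psi$ ranges over a vector bundle $\mathcal M\to\widehat\Omega$, and $\Phi$ is a continuous equivariant section of a vector bundle over the manifold $\mathcal M$.

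\begin{lem}\label{l:compact}
The zero set of $\Phi$ in $\mathcal M$ is compact. Every fixed point of $\iota$ in $\widehat\Omega$ lies in $\Omega$.
\end{lem}

\begin{proof}
Lemmas~\ref{l:improve} and~\ref{l:energy} and the estimate \eqref{e:S2} extend by continuity. At a zero we therefore have $E(s)\ge0$, which gives $|s|\le1/(4\sqrt k)$. We also have $\|z\|^2+\|\psi\|^2=O(\varepsilon t)$ by \eqref{e:E}. It follows that $|F_\tau|=O(\varepsilon)$ for every triangle, and that $|a_e|=O(\sqrt\varepsilon)$ on both spheres. The distances in (a) are at most $R_0$. So every inequality defining $\widehat\Omega$ holds with a fixed margin, and the zero set is compact.

At a point of $\widehat\Omega\setminus\Omega$, either some $U_{vw}$ is a matrix of rank one, or some $\sigma_v$ is a null line. The involution fixes no line in $\R^2$ and no null line in $\g$, so it fixes no such point.
\end{proof}

\subsection{The fixed point}
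At a fixed point of $\iota$, each $U_{vw}$ lies in $O(2)$ and each $\sigma_v$ is $\pm\sigma_0$. The signs with which the $U_{vw}$ act on $\sigma_0$ form a cocycle that is trivial on the maximal tree. As $H_1(Z)=0$, all $U_{vw}$ lie in $SO(2)$. Then all $\sigma_v=\sigma_0$ by (c), because $\Sigma$ is connected.

Let $x'$ be the Euler class. It satisfies $x'^2=x^2$ and $x'\cdot\Sigma_i=x\cdot\Sigma_i$. The orthogonal complement of $\Sigma_1$ and $\Sigma_2$ is positive definite. The projections of $x$ and $x'$ to it have the same square, which is at most $\max_sE(s)\le2\varepsilon t$. Their difference is the integral class $x-x'$, so $x'=x$.

An $SO(2)$ connection is determined by its curvature, since $H_1(Z)=0$. So the fixed set in $\mathcal M$ is an open subset of the affine space of triples $(F,s,\psi)$, where $F$ is a real cocycle in the class $x$, and $\psi$ consists of real cochains of degrees $0$ and $3$. On this space $\Phi=\Pi_-(F-\delta+\psi)$ is an affine map. Its linear part is injective. Indeed,
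\[
q(d\gamma-s\delta_2+\psi)=-ks^2\le0,
\]
so a vector of this form in the positive subspace is zero. This forces $\psi=0$, $s=0$ and $d\gamma=0$.

Let $c_j$ be the number of $j$-simplices of $K$. By Proposition~\ref{p:sign}, the dimensions of the source and target of this affine map differ by
\[
(c_1-c_0+1)+1+(c_0+c_3)-\tfrac12\Bigl(\sum c_j-\sign Z\Bigr)=1-b^-(Z)=0 .
\]
So it has exactly one zero, which is nondegenerate. At this zero $q(z+\psi)=E(s)$ exactly, so the estimates in the proof of Lemma~\ref{l:compact} hold, and the zero lies in $\mathcal M$.

Next we count the dimensions on which $\iota$ acts by $-1$ at this zero. Let $c'_j$ be the number of $j$-simplices of $\Sigma_1$. By Proposition~\ref{p:sign}, the excess of source over target is the sum of the following three terms:
\begin{align*}
Z:&\quad 2(c_1-c_0+1)+2(c_0+c_3)-\Bigl(\sum c_j+\sign Z+2x^2\Bigr)=-2b^+(Z)-2x^2,\\
\Sigma_1:&\quad 2(c_0'-1)+2c_2'-\Bigl(\sum c_j'-2\,x\cdot y\Bigr)=2\,x\cdot y,\\
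\Sigma_2:&\quad 2(\#\text{vertices of }\Gamma-1)-2\,\#\text{edges of }\Gamma=-2b_1(\Gamma).
\end{align*}
As $b^+(Z)=b+1$, the total is $2\mu$. This is positive by \eqref{e:index}.

Near the fixed zero, $\Phi$ is smooth. Add a small equivariant term, linear in the normal directions and cut off, to make its derivative there surjective. Near all other zeros $\iota$ acts freely, so a small equivariant perturbation makes $\Phi$ smooth and transverse. By Lemma~\ref{l:compact}, the component of the new zero set through the fixed point is a closed manifold of dimension $2\mu>0$. On it, $\iota$ has exactly one fixed point.

Remove an invariant ball around this point and divide by $\iota$. We obtain a compact manifold with boundary $\R P^{2\mu-1}$, over which the double cover $S^{2\mu-1}\to\R P^{2\mu-1}$ extends. This is impossible, because the class $w$ of this cover satisfies $w^{2\mu-1}[\R P^{2\mu-1}]\ne0$. This proves Theorem~\ref{t:two}.\qed

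\section{Proof of Theorems~\ref{t:pos} and~\ref{t:neg}}\label{s:main}

\begin{proof}
Take $N(b)=N_0(b)+6$, and let $B_n\subset X$ with $n>N(b)$. In both cases of Section~\ref{s:plumb} we have $N_0(b)<k\le2\ell$. So Theorem~\ref{t:two} excludes case (I) of Lemma~\ref{l:lattice}. Case (II) requires $X$ to be negative definite, which proves Theorem~\ref{t:pos}. Reversing the orientation of $Y$ and adjusting signs turns (II) into the conclusion of Theorem~\ref{t:neg}.
\end{proof}

\begin{cor}\label{c:sum}
Let $b\ge1$ and $n>N(b)$. Then $B_n$ embeds in $\#^b\CPb$ if and only if $n$ is odd or $b\ge4$.
\end{cor}

\begin{proof}
We have $V_{-4}\subset\CPb$ and $B_2\subset V_{-3}\subset\#^3\CPb$, so \eqref{e:kh} gives the embeddings. Conversely, suppose that $n$ is even and $b\le3$. The class $y$ of Theorem~\ref{t:neg} has square $-4$ in a diagonal lattice of rank $b$, so it is divisible by $2$. Then $S_1+S_3+\dots+S_{n-1}$ vanishes in $H_2(X';\Z/2)$. Hence $H^1(X_0;\Z/2)\cong H_3(X',C_n;\Z/2)$ is nonzero. As $n$ is even, every class in $H^1(\partial B_n;\Z/2)$ extends over $B_n$. So $H^1(X;\Z/2)\ne0$, a contradiction.
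\end{proof}

\begin{cor}\label{c:V}
The bundle $V_m$ contains $B_n$ for infinitely many $n$ if and only if $m=-1$ or $m=-4$.
\end{cor}

\begin{proof}
Since $V_{-4}\subset V_{-1}$, these two bundles contain $B_n$ for all odd $n$. For $m\ge0$, the bundle $V_m$ lies in a connected sum of copies of $\CP$, and Theorem~\ref{t:pos} applies.

Let $m=-j<0$. The manifold $\#^j\CPb$ contains $V_{-j}$ and a disjoint chain of $j-1$ spheres of square $-2$. Suppose that $B_n\subset V_{-j}$ with $n$ large. The classes of this chain are orthogonal to $S_2,\dots,S_{n-1}$ and have square $-2$, so they lie in the diagonal lattice $\Lambda$ of rank $j$. They are orthogonal to $S_1$, and hence to $y$. If $j\ne4$, the orthogonal complement of such a chain in $\Lambda$ is generated by a vector of square $-j$. As $y^2=-4$, this forces $j=1$.
\end{proof}

\section{``Simple'' embeddings}\label{s:simple}

Khodorovskiy calls an embedding $B_n\subset X$ \emph{simple} if $X'$ is diffeomorphic to $X\#(n-1)\CPb$. She suggested that simplicity is governed by the way a $(-1)$-sphere in $X'$ meets $C_n$, and she observed three patterns. The sphere meets only $S_{n-1}$ for the embedding in $V_{-n-1}$. It meets only $S_2$ for the embedding in $V_{-4}$. It meets $S_1$ and $S_{n-1}$ for the non-simple embeddings given by logarithmic transforms.

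For definite $X$ with $H_1(X)=0$ and $n>N(b)$, Theorem~\ref{t:neg} shows that the second pattern is always present in homology: the class $e_1$ meets only $S_2$. No class of square $-1$ follows the first pattern. In particular, $X$ contains no sphere of square $-n-1$, although topologically such spheres can exist for arbitrarily large $n$.

Our argument does not show that $e_1$ is represented by a smooth sphere. It therefore leaves open whether all these embeddings are simple. It would also be good to know the best value of $N(b)$, and in particular whether $B_2$ and $B_5$ are the only balls $B_n$ that embed in $\CP$.

\end{document}
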